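\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\renewcommand{\SS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ii}{\mathrm i}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ba}{{\bm\alpha}}
\newcommand{\bb}{{\bm\beta}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lap}{\lessapprox}
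\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\He}{He}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Random Matrices with Square-Summable Correlation Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52}
\keywords{Local law, bulk universality, correlated random matrix, Wick polynomial}

\begin{document}
\begin{abstract}
We study Hermitian random matrices whose correlations decay with the power $s$ of the distance between the entries. Erd\H os, Kr\"uger and Schr\"oder proved optimal local laws and bulk universality for $s>12$. Under a weaker form of their decay condition, we prove the optimal local laws for $s\ge1$, edges and cusps included, and bulk universality for $s>1$. Both ranges are exact for this condition: the local laws can fail for every $s<1$, and universality can fail at $s=1$. The main tool is a cumulant expansion that holds with high probability, without taking expectations.
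\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Two phenomena govern the fine spectral structure of a large mean field random matrix. On scales above the eigenvalue spacing, the resolvent is close to a deterministic matrix. This is the \emph{local law}. On the scale of the spacing, the eigenvalues have the statistics of the Gaussian ensembles. This is \emph{Wigner--Dyson--Mehta universality}. Both survive some dependence among the matrix elements. We determine how much, when dependence is measured by a power law decay of cumulants.

For independent entries we refer to \cite{EY}. The first local results for correlated entries concerned special models \cite{AEK16,Che} and general correlations with fast decay \cite{AEK}. Erd\H os, Kr\"uger and Schr\"oder \cite{EKS} treated polynomial decay. Their Assumption (CD) requires cumulants of functions of the entries to decay along a minimal spanning tree with an exponent $s>12$. The same assumption was used at regular edges in \cite{AEKS}. Erd\H os, Henheik and Riabov \cite{EHR} proved the local law throughout the spectrum, including cusps. They allow $s>2$ for cumulants of entries, but each entry must be independent of all except $N^{1/2-c}$ others. This restriction is kept in the recent work \cite{EL}. For Gaussian matrices, covariance decay with $s>2$ is enough, see \cite[Section 2.6]{EKS} and \cite{AC}. Other recent work concerns Gaussian comparison for non-linear dependence \cite{BDM} and covariance matrices with dependence inside independent columns \cite{FMPW,MM}.

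We lower the exponent from $s>12$ to $s\ge1$ for the local laws and to $s>1$ for bulk universality. No independence is assumed, and the decay is needed only for cumulants of one general function with single entries. The entries are indexed by a two-dimensional lattice, so $s=1$ is the borderline of square-summability. We show that neither range can be extended. In particular, at $s=1$ there are ensembles which obey the optimal local law and have non-universal bulk statistics.

The large exponent in \cite{EKS} comes from truncating the cumulant expansion to neighbourhoods of fewer than $\sqrt N$ entries. We expand in cavities of almost $N^2\eta$ entries, where $\eta$ is the spectral resolution in the bulk. The proof has three ingredients.

First, for $s\ge1$ polynomials of the entries in a cavity exhibit square root cancellation, even when their coefficients depend on all entries outside. We choose the cavity to be a diamond, so that each row meets its boundary only a bounded number of times. This makes the strongly correlated boundary layer harmless.

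Second, we replace the cavity by its self-energy. The resulting expansion of the resolvent converges under a Hilbert--Schmidt bound on its blocks. It gives a bound, valid with high probability, on the error of Gaussian integration by parts.

Third, we switch on the randomness along a deterministic path, while switching off the self-energy. The error bound controls the resolvent along this path. The same bound, applied to a product of two resolvents, propagates the Hilbert--Schmidt estimate.

Several ideas are borrowed. The self-energy renormalization in a multivariate cumulant expansion is central to \cite{EKS}, where the relation with Wick polynomials \cite{GS} is also discussed. Our path is a version of the characteristic flow \cite{HL,SW,EHR} with no Brownian motion. The weighted norm in the stability argument is in the spirit of \cite{HRS,AEK}. Tensor contractions are bounded by composing operators, as in \cite{MS}; tensor networks of cumulants also appear in \cite{FMPW}. Our first counterexample is a mixture of product measures, like the ensembles of \cite{FKK}. The second uses the spectral view of noise sensitivity from \cite{BKS}.

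Section \ref{sec:main} states the results. Sections \ref{sec:cum} and \ref{sec:err} contain the cumulant expansion and the error bound. The local laws are proved in Section \ref{sec:ll}, their consequences in Section \ref{sec:univ}, and the optimality in Section \ref{sec:opt}.

\section{Main results}\label{sec:main}
Let $H$ be a real symmetric or complex Hermitian $N\times N$ random matrix. Write
\[
H=A+N^{-1/2}W,\qquad A=\E H,\qquad \SS[X]=N^{-1}\E\,WXW .
\]
For $z=E+\ii\eta$ with $\eta>0$, we compare $G=(H-z)^{-1}$ with the solution $M=M(z)$ of the matrix Dyson equation
\begin{equation}\label{MDE}
-M^{-1}=z-A+\SS[M],\qquad \Im M>0 .
\end{equation}
The function $N^{-1}\Tr M$ is the Stieltjes transform of a probability measure $\mu$. We set $\rho(z)=(\pi N)^{-1}\Im\Tr M(z)$.

\subsection{Notations and conventions}
Elements $\alpha=(a,b)$ of $[N]^2$ are called labels. We put $\alpha^t=(b,a)$, $\Delta^\alpha=e_ae_b^*$ and
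\[
d(\alpha,\beta)=\min\{|\alpha-\beta|_1,\ |\alpha^t-\beta|_1\}.
\]
For $T\subset[N]^2$, the $\sigma$-algebra $\cF_T$ is generated by the entries $w_\alpha$, $\alpha\in T$, and $W_T$ is $W$ with all other entries set to zero. Joint cumulants are denoted by $\kappa$, and $\kappa(\ba)=\kappa(w_{\alpha_1},\dots,w_{\alpha_k})$ for $\ba=(\alpha_1,\dots,\alpha_k)$. A square of side $r$ is a product of two intervals of $r$ integers, intersected with $[N]^2$.

The operator, trace, Hilbert--Schmidt and entrywise maximum norms are $\|X\|$, $\|X\|_1$, $\|X\|_2$ and $\|X\|_{\max}$. None of them is normalized. We write $\av X=N^{-1}\Tr X$ and $X_{\vx\vy}=\vx^*X\vy$, and $P_I$ is the coordinate projection onto $I\subset[N]$. Throughout, $\vx,\vy$ are deterministic unit vectors and $B$ is a deterministic matrix.

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le N^\epsilon Y+N^{-D}$ w.o.p.\ for all $\epsilon,D>0$, uniformly in all deterministic parameters. Polynomially many such bounds hold simultaneously. They extend from a fine grid to a continuous parameter whenever the Lipschitz constants are polynomial in $N$. The relations $\lesssim$ and $\sim$ hide constants independent of $N$.

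\subsection{Assumptions}
We keep the lettering of \cite{EKS}.

\smallskip\noindent\textbf{(A)} (Bounded expectation) $\|A\|\le C$.

\smallskip\noindent\textbf{(B)} (Finite moments) $\E|w_\alpha|^q\le C_q$ for all $q$ and $\alpha$.

\smallskip
For a nonempty set $T$ of labels and $\ba=(\alpha_1,\dots,\alpha_k)$ define
\[
\varkappa_T(\ba)=\sup_{f\in L^2(\cF_T),\ \|f\|_{L^2}\le1}|\kappa(f,w_{\alpha_1},\dots,w_{\alpha_k})|,\qquad
\ft(T;\ba)=\max_{\text{trees}}\ \prod_{e}\frac1{1+d(e)} .
\]
The maximum is over spanning trees on the $k+1$ vertices $T,\alpha_1,\dots,\alpha_k$. It is attained at a minimal spanning tree.

\smallskip\noindent\textbf{(CD$_s$)} (Correlation decay) For all $k\ge1$ and $\epsilon>0$, we have $\varkappa_T(\ba)\le C_{k,\epsilon}N^\epsilon\,\ft(T;\ba)^s$ for all $T$ and $\ba$.

\smallskip\noindent\textbf{(E)} (Flatness) $c\av X\le\SS[X]\le C\av X$ for all $X\ge0$.

\smallskip\noindent\textbf{(F)} (Fullness) $\E|\Tr BW|^2\ge c\Tr B^2$ for all $B$ in the symmetry class of $H$.

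\begin{remark}
Assumption (CD) of \cite{EKS} imposes the tree decay on cumulants of arbitrary functions $f_1(W),\dots,f_{k+1}(W)$. Choosing $f_1$ of unit $L^2$ norm, and single entries for the other functions, gives (CD$_s$) with the same $s$ and without the factor $N^\epsilon$. If the decay is known only with $\|f\|_{L^\infty}$ in place of $\|f\|_{L^2}$, then H\"older's inequality and (B) give (CD$_{s'}$) for all $s'<s/2$. In that case our positive results hold for $s>2$.
\end{remark}

\subsection{Local law}
\begin{theorem}[Local law outside of the spectrum]\label{thm:out}
Assume (A), (B) and (CD$_s$) with $s\ge1$. For every $\epsilon>0$ there is $\delta>0$ such that, for all $\vx,\vy,B$, the following holds w.o.p. All eigenvalues of $H$ lie within distance $N^{-\delta}$ of $\supp\mu$, and
\[
|(G-M)_{\vx\vy}|\le\frac{N^\epsilon}{(1+|z|)^2\sqrt N},\qquad |\av{B(G-M)}|\le\frac{N^\epsilon\|B\|}{(1+|z|)^2N}
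\]
for all $z$ with $\dist(z,\supp\mu)\ge N^{-\delta}$.
\end{theorem}

Inside the spectrum we use the domain
\[
\mathbb D^\delta=\big\{E+\ii\eta:\ \eta\ge N^{-1},\ \|M(E+\ii\eta')\|\le N^\delta\text{ for all }\eta'\ge\eta\big\}.
\]

\begin{theorem}[Local law in the spectrum]\label{thm:in}
Assume (A), (B), (E) and (CD$_s$) with $s\ge1$. For every $\epsilon>0$ there is $\delta>0$ such that, for all $\vx,\vy,B$, w.o.p.
\[
|(G-M)_{\vx\vy}|\le N^\epsilon\bigg(\sqrt{\frac{\rho(z)}{N\eta}}+\frac1{N\eta}\bigg),\qquad
|\av{B(G-M)}|\le\frac{N^\epsilon\|B\|}{N\eta}\qquad\text{for all }z\in\mathbb D^\delta .
\]
\end{theorem}

Under (A) and (E), it is known \cite[Propositions 2.2 and 4.2]{AEK} that $\rho$ extends to the real line as the density of $\mu$, and that
\begin{equation}\label{holder}
\rho\text{ is H\"older continuous uniformly in }N,\qquad \|M(z)\|\lesssim\big(\rho(z)+\dist(z,\supp\mu)\big)^{-1}.
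\end{equation}
Hence $\mathbb D^\delta$ contains all $z$ with $\eta\ge N^{-1}$ and $\rho(E)+\dist(E,\supp\mu)\ge N^{-c\delta}$. This includes the domain of \cite[Theorem 2.2]{EKS}. Edges and cusps are covered whenever $M$ is bounded there, as is assumed in \cite{AEKS,EHR}.

\subsection{Delocalization, rigidity and universality}
Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, and $\vu_j$ the normalized eigenvectors. Fix constants $c_0,C_0>0$.

\begin{corollary}[Delocalization and bulk rigidity]\label{cor:rig}
Under the assumptions of Theorem \ref{thm:in}, $|\vx^*\vu_j|\prec N^{-1/2}$ for all $j$ with $\sup_{\eta>0}\|M(\lambda_j+\ii\eta)\|\le C_0$. If $\rho(E)\ge c_0$ and $j=\lceil N\mu((-\infty,E])\rceil$, then $\lambda_j-E\prec N^{-1}$.
\end{corollary}

\begin{theorem}[Bulk universality]\label{thm:univ}
Assume (A), (B), (E), (F) and (CD$_s$) with $s>1$. Let $\rho(E)\ge c_0$ and $O\in C_c^\infty(\mathbb R^k)$. Then, for some $c>0$,
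\[
\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}O\big(N\rho(E)(\lambda_{j_1}-E),\dots,N\rho(E)(\lambda_{j_k}-E)\big)=\int_{\mathbb R^k}O\,\Upsilon_k+\mathcal O(N^{-c}),
\]
where $\Upsilon_k$ is the $k$-point function of the GOE or GUE bulk process, according to the symmetry class of $H$.
\end{theorem}

\subsection{Optimality of the exponent}
\begin{theorem}\label{thm:opt}
There are real symmetric ensembles satisfying (A), (B), (E) and (F) with the following properties.
\begin{enumerate}
\item[(a)] For any given $s\in(0,1)$, (CD$_s$) holds, but $|\av{G(\ii)-M(\ii)}|\ge cN^{-s}$ with probability at least $1/3$ for large $N$. Thus Theorems \ref{thm:out} and \ref{thm:in} fail for $s<1$.
\item[(b)] (CD$_1$) holds and $\rho(0)\to1/\pi$, but the local correlation functions at $E=0$ do not all converge to those of the GOE. Thus Theorem \ref{thm:univ} fails for $s\le1$.
\end{enumerate}
\end{theorem}

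\begin{remark}
Theorem \ref{thm:opt} concerns (CD$_s$). We do not claim that the exponent $1$ is also necessary in the smaller class where the decay is imposed on cumulants of several general functions. We do not treat the non-metric Assumptions (C), (D) of \cite{EKS}, gap statistics, or universality at edges and cusps. Nor do we recover the refinements of the averaged law in \cite{AEKS,EHR}, which concern low rank $B$ and energies just outside the support.
\end{remark}

In Sections \ref{sec:cum}--\ref{sec:ll} we assume (A), (B) and (CD$_1$).

\section{Multivariate cumulant expansion with high probability}\label{sec:cum}
\subsection{Wick polynomials and cumulant norms}
We treat the $N^2$ entries as separate formal variables, with derivatives $\partial_\alpha$. This covers both symmetry classes. The Wick polynomials are defined by the formal power series
\[
\wick{w_\ba}=\partial_{u_{\alpha_1}}\cdots\partial_{u_{\alpha_k}}\frac{e^{u\cdot w}}{\E e^{u\cdot w}}\Big|_{u=0}.
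\]
The following standard facts \cite{GS} can be read off from the generating function. Wick polynomials are differentiated like monomials, and they are centred for $k\ge1$. Moreover $\E f\,\wick{w_\ba}=\kappa(f,w_{\alpha_1},\dots,w_{\alpha_k})$, so
\begin{equation}\label{condexp}
\varkappa_T(\ba)=\big\|\E[\wick{w_\ba}\mid\cF_T]\big\|_{L^2}.
\end{equation}
For $T=\emptyset$ this is zero. Finally, if $[k]=X_1\sqcup\dots\sqcup X_p$, then
\begin{equation}\label{product}
\prod_{i=1}^p\wick{w_{\ba_{X_i}}}=\sum_{F\subset[k]}\ \sum_{\pi}\kappa^\pi(\ba)\,\wick{w_{\ba_F}},\qquad \kappa^\pi(\ba)=\prod_{X\in\pi}\kappa(\ba_X).
\end{equation}
Here $\pi$ runs over the partitions of $[k]\setminus F$ with no block contained in a single $X_i$. We call $(F,\pi)$ a diagram.

Call a set $S$ of labels \emph{$T$-admissible} if it lies in a square of side at most $d(S,T)$. For such sets
\begin{equation}\label{MS}
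\sum_{\ba\in S_1\times\dots\times S_k}\ft(T;\ba)^2\lesssim(\log N)^k,\qquad\text{hence}\qquad
\sum_{\ba\in S_1\times\dots\times S_k}\varkappa_T(\ba)^2\prec1 .
\end{equation}
Indeed, fix a tree, root it at $T$ and sum from the leaves. A vertex $\alpha_i$ attached to $T$ contributes at most $|S_i|\,d(S_i,T)^{-2}\le1$. Any other vertex contributes $O(\log N)$. The proofs of the local laws use (CD$_1$) only through \eqref{MS}.

For $r\in\{1,2,4,\dots\}$, let $\kappa^r(\ba)=\kappa(\ba)\mathbf 1(r\le1+\operatorname{diam}\ba<2r)$. A \emph{flattening} of a tensor is a matrix obtained by dividing its arguments into two nonempty groups.

\begin{lemma}\label{lem:cum}
Fix $k\ge2$. For every square $S$ of side $r$,
\begin{equation}\label{cumHS}
\sum_{\alpha_1\in S}\ \sum_{\alpha_2,\dots,\alpha_k}|\kappa^r(\ba)|^2\prec1 .
\end{equation}
Every flattening of the tensor $|\kappa(\ba)|$ has operator norm $\prec1$.
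\end{lemma}

\begin{proof}
Let $h_k^2$ be the maximum of the left side of \eqref{cumHS} over $r$ and $S$. On the support of $\kappa^r$, any one label determines the dyadic square of side $r$ containing $\alpha_1$, up to $O(1)$ choices. A flattening of $|\kappa^r|$ is therefore a sum of pieces of norm at most $h_k$, and each row and column meets $O(1)$ pieces. Thus the flattenings of $|\kappa|$ have norm $O(h_k\log N)$.

We prove $h_k\prec1$ by induction, assuming it for orders $2,\dots,k-1$. Let $b_n$ be the norm of the map $c\mapsto\sum_\bb c(\bb)\wick{w_\bb}$ from $\ell^2$ to $L^2$, on tensors of order $n$. By \eqref{product}, its Gram matrix is a sum of tensor products of flattenings of total order $2n$. Hence
\begin{equation}\label{bn}
b_n\prec1+h_k^{1/2}\qquad(2n\le k).
\end{equation}

For bounded $r$, \eqref{cumHS} follows from (B). For large $r$, cover the contributing tuples by $O(1)$ products $S_1\times\dots\times S_k$ of squares of side $r'=\lfloor r/(10k)\rfloor$. A tuple of diameter at least $r-1$ splits into two groups at distance at least $r/k$. So for each product there is a splitting $[k]=X\sqcup Y$ with $1\le|Y|\le k/2$, such that the $S_i$, $i\in X$, are admissible for $T=\bigcup_{j\in Y}S_j$. Duality, \eqref{condexp} and \eqref{MS} give
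\[
\sum_{\ba\in S_1\times\dots\times S_k}\big|\E\,\wick{w_{\ba_X}}\,\wick{w_{\ba_Y}}\big|^2\le b_{|Y|}^2\sum_{\ba_X}\varkappa_T(\ba_X)^2\prec b_{|Y|}^2 .
\]
By \eqref{product}, the expectation equals $\kappa(\ba)$ plus products of cumulants of lower order. Each of the latter involves both $X$ and $Y$, so its arguments have diameter comparable to $r$. By induction these products have $\ell^2$ norm $\prec1$. With \eqref{bn} we obtain $h_k\prec1+h_k^{1/2}$, and therefore $h_k\prec1$.
\end{proof}

\begin{lemma}[Square root cancellation]\label{lem:conc}
Let $S_1,\dots,S_n$ be $T$-admissible and let $c$ be an $\cF_T$-measurable tensor on $S_1\times\dots\times S_n$. Then $\sum_\ba c(\ba)\wick{w_\ba}\prec\|c\|_{\ell^2}$.
\end{lemma}

\begin{proof}
We may assume $\|c\|_{\ell^2}\le1$. Call the sum $\mathcal Z$. Its conjugate has the same form, with transposed sets, which are again admissible. By \eqref{product},
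\[
|\mathcal Z|^{2p}=\sum_{(F,\pi)}\sum_{\ba_F}c^{F,\pi}(\ba_F)\,\wick{w_{\ba_F}} .
\]
Here $c^{F,\pi}$ is a contraction of $2p$ copies of $c$ or $\bar c$ with cumulants, and each cumulant is attached to at least two copies.

Order the copies, and insert each cumulant directly after the first copy to which it is attached. Regard every tensor as a linear map from the indices it shares with earlier tensors to its remaining indices. Copies of $c$ and $\bar c$ give maps of norm at most one. Cumulants give flattenings, which have norm $\prec1$. The tensor $c^{F,\pi}$ is obtained by composing these maps, tensored with identities. Hence $\|c^{F,\pi}\|_{\ell^2}\le C_{p,\epsilon}N^\epsilon$ surely.

Now condition on $\cF_T$. Cauchy--Schwarz, \eqref{condexp} and \eqref{MS} give $\E|\mathcal Z|^{2p}\prec1$. Markov's inequality completes the proof.
\end{proof}

\subsection{Diamonds}\label{sec:diam}
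Let $Q$ be a square of side $L\le N$ and fix $\alpha_Q\in Q$. The \emph{cavity} of $Q$ is
\[
U=\{\alpha: d(\alpha,\alpha_Q)\le3L\}.
\]
It is the union of a diamond and its transpose, and $d(Q,U^c)\ge L$. Let $P$ project onto the indices that occur in $U$. They lie in two intervals of length $O(L)$.

We partition $U$ into \emph{cells}. A cell of dyadic scale $r$ is a nonempty set
\[
\{\alpha\in I\times J:\ r\le3L+1-d(\alpha,\alpha_Q)<2r\},
\]
where $I,J$ are dyadic intervals of length $r$. Every cell is $U^c$-admissible, and $Q$ meets $O(1)$ cells. Since the sides of a diamond have slope $\pm1$,
\begin{equation}\label{matching}
\text{among the cells of a given scale, each $I$ occurs with $O(1)$ intervals $J$, and conversely.}
\end{equation}
For a tensor $c$ on $U^k$, put
\[
\|c\|_U=\sum_{S_1,\dots,S_k\ \text{cells}}\|c\|_{\ell^2(S_1\times\dots\times S_k)},
\]
with $\|c\|_U=|c|$ for $k=0$. By Lemma \ref{lem:conc},
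\begin{equation}\label{concU}
\sum_{\ba\in U^k}c(\ba)\,\wick{w_\ba}\prec\|c\|_U\qquad\text{for $\cF_{U^c}$-measurable }c .
\end{equation}

\begin{lemma}[Bound on diagrams]\label{lem:diag}
Let $g_1,\dots,g_k$ be matrices. Let $(F,\pi)$ be a diagram on $[k]$ in which $\pi$ has no singleton and no block $\{i,i+1\}$, $i<k$. Suppose either that $g_k$ has rank one, or that $k\ge2$ and $\{k,1\}\notin\pi$. Then the tensor
\[
c(\ba_F)=\sum_{\alpha_i\in U,\ i\notin F}\big|\kappa^\pi(\ba)\Tr(\Delta^{\alpha_1}g_1\cdots\Delta^{\alpha_k}g_k)\big|
\]
satisfies $\|c\|_U\le C_{k,\epsilon}N^\epsilon\prod_i\|Pg_iP\|_2$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
We may replace $g_i$ by $Pg_iP$. At the cost of a power of $\log N$, fix a scale for the cell of each $i\in F$ and for each cumulant. Divide the range of $\alpha_i=(a_i,b_i)$ into dyadic squares $I_i\times J_i$ of the corresponding scale. The trace is $\prod_i(g_i)_{b_ia_{i+1}}$, with cyclic indexing. By Cauchy--Schwarz and \eqref{cumHS}, one choice of squares contributes at most
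\begin{equation}\label{blocks}
N^\epsilon\prod_i\|P_{J_i}g_iP_{I_{i+1}}\|_2 .
\end{equation}
If $g_k$ has rank one, we split the last factor into a factor depending on $J_k$ and a factor depending on $I_1$.

The choices of squares fall into $O(1)$ families, parametrized as follows. For $i\in F$, by \eqref{matching}, one parameter determines both $I_i$ and $J_i$ injectively. For a block of $\pi$, all squares are within $O(1)$ steps of the first one or of its transpose. So there are two parameters, and for each $i$ in the block one of them determines $I_i$ and the other determines $J_i$, again injectively.

Every parameter occurs in at least two different factors of \eqref{blocks}. For $i\in F$ and for blocks of size two, this is ensured by the hypotheses. For larger blocks it holds because a factor involves at most two intervals. If every variable occurs in at least two of the functions $f_j$, then $\sum\prod_j|f_j|\le\prod_j\|f_j\|_{\ell^2}$. This follows by applying Cauchy--Schwarz to one variable at a time. Applied to \eqref{blocks}, it proves the lemma.
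\end{proof}

\subsection{Expansion formula}
For a scalar function $q$, let $\partial^nq$ be the tensor $(\partial_\bb q)_{\bb\in U^n}$. For a family $p=(p_\alpha)_{\alpha\in U}$, let $\partial^np$ be the tensor $(\partial_\bb p_\alpha)$ on $U^{n+1}$. All derivatives are evaluated at $W$.

\begin{proposition}\label{prop:exp}
Let $p_\alpha$, $\alpha\in U$, be polynomials of degree at most $R$ in the entries of $W_U$, with $\cF_{U^c}$-measurable coefficients. Then
\begin{equation}\label{expansion}
\sum_{\alpha}w_\alpha p_\alpha=\sum_{n=1}^R\frac1{n!}\sum_{(\alpha,\bb)\in U^{n+1}}\kappa(\alpha,\bb)\,\partial_\bb p_\alpha+\sum_{n=0}^R\frac1{n!}\sum_{(\alpha,\bb)\in U^{n+1}}c_n(\alpha,\bb)\,\wick{w_\alpha w_\bb},
\end{equation}
where the $c_n$ are $\cF_{U^c}$-measurable and
\begin{equation}\label{cn}
c_n(\alpha,\bb)\prec\sum_{j=0}^{R-n}\|\partial^j(\partial_\bb p_\alpha)\|_U,\qquad \|c_n\|_U\prec\sum_{j=n}^R\|\partial^jp\|_U .
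\end{equation}
\end{proposition}

\begin{proof}
Expand $p_\alpha=\sum_n\frac1{n!}\sum_\bb c_n(\alpha,\bb)\wick{w_\bb}$, with $c_n$ symmetric in $\bb$. By \eqref{product},
\[
w_\alpha\,\wick{w_\bb}=\wick{w_\alpha w_\bb}+\sum_{\emptyset\ne X\subset[n]}\kappa(\alpha,\bb_X)\,\wick{w_{\bb_{[n]\setminus X}}} .
\]
Together with the rule for differentiating Wick polynomials, this gives \eqref{expansion}.

Let $q$ be a scalar polynomial of the same kind, with Wick coefficients $a_n$. We claim that $a_0\prec\sum_j\|\partial^jq\|_U$, and argue by induction on the degree. For $n\ge1$, $a_n(\bb)$ is the constant Wick coefficient of $\partial_\bb q$. The induction hypothesis and Minkowski's inequality give $\|a_n\|_U\prec\sum_{j\ge n}\|\partial^jq\|_U$. By \eqref{concU}, $q-a_0\prec\sum_{n\ge1}\|a_n\|_U$, which proves the claim. Taking $q=\partial_\bb p_\alpha$ gives the first bound in \eqref{cn}. The second follows by Minkowski's inequality.
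\end{proof}

\section{Bound on the error}\label{sec:err}
In this section
\[
G=(\widehat W-Z)^{-1},\qquad \widehat W=\sqrt{t/N}\,W,
\]
where $t\in[0,1]$ and $Z$ is a deterministic matrix with $\Im Z\ge N^{-2}$ and $\|Z\|\le N^2$. We measure blocks by
\[
[X]_L=N^{-1/2}\max\big\{\|P_IXP_J\|_2:\ I,J\text{ intervals of length at most }L\big\}.
\]
Fix $\nu>0$ and a deterministic path of such pairs that starts at a pair with $t=0$ and ends at $(t,Z)$. We require its length in the variables $(\sqrt t,Z)$ to be polynomial in $N$. Let
\begin{equation}\label{Omega}
\Omega=\big\{[G]_L\le N^{-\nu}\text{ along the whole path}\big\}.
\end{equation}

A \emph{word} is a product $Y=B_0G_1B_1\cdots G_mB_m$, where $m$ is bounded, $G_i\in\{G,G^*\}$, and the $B_i$ are deterministic with $\|B_i\|\le N^C$. A \emph{cut} $(Y_0,\dots,Y_n)$ of $Y$, $n\ge0$, is obtained by $n$ times replacing a resolvent $G_i$ with $G_i\,|\,G_i$, and then separating the word at the bars. Since $\partial_\beta G_i=-\sqrt{t/N}\,G_i\Delta^\beta G_i$, the derivative $\partial_\bb\Tr\Delta^\alpha Y$ is a sum of terms
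\begin{equation}\label{cutterm}
(-\sqrt{t/N})^n\Tr\big(\Delta^\alpha Y_0\Delta^{\beta_1}Y_1\cdots\Delta^{\beta_n}Y_n\big)
\end{equation}
over cuts and over orderings of $\bb$. The error of Gaussian integration by parts is
\[
\cD(Y)=N^{-1/2}\sum_\alpha\Big(w_\alpha-\sum_\beta\kappa(\alpha,\beta)\partial_\beta\Big)\Tr\Delta^\alpha Y .
\]

\begin{theorem}[Bound on the error]\label{thm:err}
On $\Omega$, for every word $Y$,
\begin{equation}\label{err}
\cD(Y)\prec\frac{N^2}{L^2}\max_{\mathrm{cuts}}\prod_j[Y_j]_L,\qquad\text{and}\qquad
\cD(G\vy\vx^*G)\prec\frac{\sqrt N}{L}\|G^*\vx\|\,\|G\vy\| .
\end{equation}
\end{theorem}

\subsection{Expansion around the cavity}
We recall a fact from free probability \cite{Leh,HT,HRS}. Let $\mathcal T[X]=\sum_jT_jXT_j$ with Hermitian matrices $T_j$. Let $\mathbf s=\sum_jT_j\otimes s_j$, where the $s_j$ are free standard semicircular elements with respect to a trace $\varphi$. Then $\|\mathbf s\|\le2\|\mathcal T[1]\|^{1/2}$, and for $\Im Z>0$
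\begin{equation}\label{free}
K=(\mathrm{id}\otimes\varphi)(\mathbf s-Z\otimes1)^{-1}\quad\text{is the unique solution of}\quad -K^{-1}=Z+\mathcal T[K],\ \ \Im K>0 .
\end{equation}
The self-energy of any Hermitian random matrix has this form.

Fix $Q$, $U$ and $P$ as in Section \ref{sec:diam}. Put $\SS_U[X]=N^{-1}\sum_{\alpha,\beta\in U}\kappa(\alpha,\beta)\Delta^\alpha X\Delta^\beta$, and define $K$ by
\[
K^{-1}=\widehat W_{U^c}-Z-\Sigma,\qquad\Sigma=t\SS_U[K],\qquad\Im K>0 .
\]
By \eqref{free}, $K$ is $\cF_{U^c}$-measurable and $\|K\|\le N^2$. Moreover, w.o.p.\ it has a polynomial Lipschitz constant in $(\sqrt t,Z)$. Consider
\[
G(\zeta)=(K^{-1}+\zeta\widehat W_U+\zeta^2\Sigma)^{-1},
\]
so that $G(1)=G$. Let $K_k$ be its Taylor coefficients at $\zeta=0$, and let $K_{>R}=G-\sum_{k\le R}K_k$.

\begin{lemma}\label{lem:cav}
On $\Omega$, for every fixed $k\ge0$,
\begin{equation}\label{Kk}
N^{-1/2}\|PK_kP\|_2\prec N^{-\nu(k+1)},\qquad\|K_k\|\prec N^{C-\nu k},
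\end{equation}
with $C$ independent of $k$. The matrix $K_{>R}$ obeys the bounds for $k=R+1$. Furthermore,
\begin{equation}\label{GK}
(G-K)_{\vx\vy}\prec N^{-1/2}\|PG^*\vx\|\,\|PG\vy\| .
\end{equation}
\end{lemma}

\begin{proof}
The coefficient $K_k$ is the sum of all products $K(-X_1)K\cdots(-X_j)K$ of total order $k$. Here each $X_i$ is either $\widehat W_U$, of order one, or $\Sigma$, of order two. Expand the products of entries of $W_U$ by \eqref{product}. A factor $\Sigma$ equals the contraction of two neighbouring factors $\widehat W_U$ by a covariance, but it enters with the opposite sign. A diagram with $l$ blocks of the form $\{i,i+1\}$ therefore carries the factor $(1-1)^l$. So
\[
(K_k)_{\vx\vy}=(-\sqrt{t/N})^k\sum_{(F,\pi)}\sum_{\ba\in U^k}\kappa^\pi(\ba)\,\wick{w_{\ba_F}}\;\vx^*K\Delta^{\alpha_1}K\cdots\Delta^{\alpha_k}K\vy ,
\]
where $\pi$ has no singleton and no such block. Let $\theta=N^{-1/2}\|PKP\|_2$. We apply \eqref{concU} and Lemma \ref{lem:diag} with $g_k=K\vy\vx^*K$, and find
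\begin{equation}\label{Kkiso}
(K_k)_{\vx\vy}\prec N^{-1/2}\theta^{k-1}\|PK^*\vx\|\,\|PK\vy\|,\qquad k\ge1 .
\end{equation}

The recursion $K^{-1}K_k+\widehat W_UK_{k-1}+\Sigma K_{k-2}=0$ gives
\[
K_{>R}=-G\big(\widehat W_UK_R+\Sigma K_{R-1}+\Sigma K_R\big).
\]
On the event $\theta\le N^{-\nu/2}$, this is smaller than any given power of $N$ once $R$ is large. Hence on this event $K_{>R}$ satisfies \eqref{Kkiso} with $k=R+1$, for every $R\ge0$. In particular $N^{-1/2}\|P(G-K)P\|_2\prec\theta^2$.

It follows that, w.o.p.\ on $\Omega$, the inequality $\theta\le N^{-\nu/2}$ implies $\theta\lesssim N^{-\nu}$ at all points of a fine grid on the path. At the start of the path $K=G$. By Lipschitz continuity, $\theta\lesssim N^{-\nu}$ throughout. Now \eqref{Kk} follows from \eqref{Kkiso}.

The bound on $K_{>0}=G-K$ also gives $\|P(G-K)\vy\|\prec\theta\|PK\vy\|$. Thus $\|PK\vy\|\prec\|PG\vy\|$, and likewise for the adjoint. This proves \eqref{GK}.
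\end{proof}

\begin{lemma}[Polynomial approximation]\label{lem:poly}
Let $Y$ be a sum of at most $N^C$ words, and let $f_\alpha=\mathbf 1(\alpha\in Q)\Tr\Delta^\alpha Y$. For every $D$ there are $R$ and polynomials $p_\alpha$ as in Proposition \ref{prop:exp}, vanishing for $\alpha\notin Q$, such that on $\Omega$
\[
\|\partial^n(f-p)\|_U\prec N^{-D},\qquad0\le n\le R .
\]
The resolvents may belong to different matrices $Z$, provided that $\Omega$ holds for each of them.
\end{lemma}

\begin{proof}
It suffices to treat one word. Replace $G$ by $G(\zeta)$ and $G^*$ by $G(\bar\zeta)^*$. Let $p_\alpha$ be the Taylor polynomial of degree $R$ in $\zeta$ of the resulting $f_\alpha$, evaluated at $\zeta=1$. Each $\partial_\beta$ produces a factor $\zeta$. So $\partial^np$ is obtained from \eqref{cutterm} by inserting $G=\sum_{k\le R}K_k+K_{>R}$ and keeping the terms of total order at most $R-n$.

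We estimate the other terms by Lemma \ref{lem:diag} with $\pi=\emptyset$. For $n=0$ we use instead that $Q$ meets $O(1)$ cells. At least $n-m$ pieces of a cut are single resolvents, and for these we use the first bound in \eqref{Kk}. The remaining pieces contain at most $2m$ resolvents, for which we use the second. The result is $\prec N^{C'}N^{-\nu(n-m)}N^{-\nu(R-n)}$, with $C'$ independent of $R$. Choose $R$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:err}}
Tile $[N]^2$ with squares $Q$ of side $L$. For each of them, combine Lemma \ref{lem:poly} with Proposition \ref{prop:exp}. By \eqref{cumHS}, cumulant tensors of every order have $\ell^2$ norm $\prec N$. We may therefore replace $p$ by $f$, and obtain, for any given $D$ and large $R$,
\begin{equation}\label{onebox}
\begin{split}
\sum_{\alpha\in Q}\Big(w_\alpha-\sum_{\beta\in U}\kappa(\alpha,\beta)\partial_\beta\Big)f_\alpha
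&=\sum_{n=2}^R\frac1{n!}\sum_{Q\times U^n}\kappa(\alpha,\bb)\partial_\bb f_\alpha\\
&\quad+\sum_{n=0}^R\frac1{n!}\sum_{Q\times U^n}c_n(\alpha,\bb)\wick{w_\alpha w_\bb}+O_\prec(N^{-D}).
\end{split}
\end{equation}
For the first sum we use Lemma \ref{lem:diag} with a single block, of size $n+1\ge3$. For the second we use \eqref{concU}, \eqref{cn} and Lemma \ref{lem:diag} with $\pi=\emptyset$, together with $\|f\|_U\lesssim\|PYP\|_2$. The contribution of \eqref{onebox} to $\cD(Y)$ is thus
\[
\prec\max_{\mathrm{cuts}}\prod_j\big(N^{-1/2}\|PY_jP\|_2\big),
\]
where only cuts with $n\le R$ occur. There are $O(N^2/L^2)$ squares, in agreement with the first bound in \eqref{err}. For $Y=G\vy\vx^*G$, one piece of every cut is $Y$ and the others are $G$. The contribution is then $\prec N^{-1/2}\|PG^*\vx\|\|PG\vy\|$. Since $\sum_Q\|P\vv\|^2\lesssim(N/L)\|\vv\|^2$, summation agrees with the second bound.

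It remains to treat the covariance terms with $\alpha\in Q$ and $\beta\notin U$. They belong to $\kappa^r$ with $r\ge L/2$. Fix such an $r$, and let $\alpha$ range over a dyadic square $S$ of side $r$. All indices of $\alpha$ and $\beta$ then lie in $O(1)$ intervals of length $r$. Let $P_S$ project onto them. By Cauchy--Schwarz and \eqref{cumHS}, these terms contribute, in absolute value,
\[
\prec N^{-1}\sum_{\text{cuts }(Y_0,Y_1)}\|P_SY_0P_S\|_2\,\|P_SY_1P_S\|_2 .
\]
We have $\|P_SXP_S\|_2\lesssim(r/L)\sqrt N[X]_L$, and there are $O(N^2/r^2)$ squares $S$. This gives the first bound. For the second, use this estimate for the piece $G$, and $\sum_S\|P_S\vv\|^2\lesssim(N/r)\|\vv\|^2$ for the piece of rank one. \qed

\section{Stability and proof of the local law}\label{sec:ll}
\subsection{The self-energy}
As in \cite{EKS}, we split the covariance into a cross part and a direct part. Let $\kappa_c(ab,cd)$ be the restriction of $\kappa(ab,cd)$ to $|a-d|+|b-c|\le|a-c|+|b-d|$, and let $\kappa_d=\kappa-\kappa_c$. Through the formula $\SS[X]_{ad}=N^{-1}\sum_{b,c}\kappa(ab,cd)X_{bc}$, this defines $\SS=\SS_c+\SS_d$.

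\begin{lemma}\label{lem:S}
Deterministically, for all matrices $X$,
\begin{equation}\label{Sb}
\|\SS[X]\|\prec\|X\|_{\max},\qquad\|\SS[X]\|+\|\SS_c[X]\|\prec N^{-1}\|X\|_1,\qquad\|\SS_d[X]\|_2\prec N^{-1}\|X\|_2 .
\end{equation}
If $X$ is random, $\Xi$ is deterministic and $\av{BX}\prec\Xi$ uniformly in $\|B\|\le1$, then $\|\SS_c[X]\|\prec\Xi$.
\end{lemma}

\begin{proof}
The first two bounds follow by testing with $\vx,\vy$, since the matrix $|\kappa(\alpha,\beta)|$ has norm $\prec1$. For the second it suffices to take $X$ of rank one. On the support of $\kappa_d^r$, each of $(b,c)$ and $(a,d)$ determines the dyadic square of side $r$ containing $(a,b)$, up to $O(1)$ choices. So the third bound follows from \eqref{cumHS}, as in the proof of Lemma \ref{lem:cum}.

For the last claim, fix $r$. The matrix $\SS_c^r[X]$ has band width $O(r)$. It therefore suffices to bound $\|P_I\SS_c^r[X]P_J\|_2$ for intervals $I,J$ of length $r$. Take independent random signs $\sigma_{ad}$, and put $B_{cb}=\sum_{a\in I,d\in J}\sigma_{ad}\kappa_c^r(ab,cd)$. This matrix also has band width $O(r)$. By Khintchine's inequality and \eqref{cumHS}, its $r\times r$ blocks have Hilbert--Schmidt norm $\prec1$. Hence $\|B\|\prec1$, and
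\[
\sum_{a\in I,\,d\in J}\sigma_{ad}\,\SS_c^r[X]_{ad}=\av{BX}\prec\Xi .
\]
Conditionally on $X$, the left side has modulus at least $\frac12\|P_I\SS_c^r[X]P_J\|_2$ with probability bounded below, by the Paley--Zygmund inequality. The claim follows.
\end{proof}

Fix $z$ and put
\[
\Gamma=\eta+\SS[\Im M],\qquad\varrho=\|\Gamma\|,\qquad\|X\|_\Gamma=\|\Gamma^{-1/2}X\Gamma^{-1/2}\| .
\]
By \eqref{MDE}, $\Im M=M\Gamma M^*=M^*\Gamma M$. Cauchy--Schwarz in the expectation defining $\SS$ shows that
\begin{equation}\label{CP}
\SS[Y\Gamma Y^*]\le q\Gamma\ \text{ and }\ \SS[Y^*\Gamma Y]\le q\Gamma\qquad\text{imply}\qquad\|\SS[YXY]\|_\Gamma\le q\|X\|_\Gamma .
\end{equation}

\subsection{Bootstrapping along a deterministic path}
Let
\[
Z_t=z-A+(1-t)\SS[M],\qquad G_t=(\sqrt{t/N}\,W-Z_t)^{-1},\qquad0\le t\le1 .
\]
Then $G_0=M$ and $G_1=G(z)$.

\begin{proposition}\label{prop:flow}
Let $0<\gamma\le1$, $0<\xi\le\gamma/30$ and $\delta=c\xi$, where $c>0$ is a small absolute constant. Suppose that $|z|\le N^\delta$, $\|M\|\le N^\delta$ and $N\eta\varrho\ge N^\gamma$. Suppose also that either (E) holds or $\varrho\le N^\delta\eta$. Then
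\[
(G-M)_{\vx\vy}\prec N^{2\xi}\sqrt{\frac\varrho{N\eta}},\qquad\av{B(G-M)}\prec\frac{N^{3\xi}\|B\|}{N\eta}.
\]
Moreover, the event \eqref{Omega} holds w.o.p.\ for this path, with $\nu=\xi/4$ and $L=\lfloor N^{1-\xi}\sqrt{\eta/\varrho}\rfloor$.
\end{proposition}

\begin{proof}
We write $X\lap Y$ for $X\prec N^{C\delta}Y$, with an absolute constant $C$. We have $\varrho\lap1$, and in both cases of the hypothesis $\Gamma\ge N^{-\delta}\varrho$. Define
\[
\tau=\tau_t=1-t+\frac{t\eta}\varrho,\qquad\psi=\psi_t=(N\tau)^{-1/2},\qquad L=L_t=\lfloor N^{1-\xi}\sqrt\tau\rfloor .
\]
Then $\tau$ is non-increasing, $\tau\ge N^{-1}$, and
\[
\Im Z_t=(1-t)\Gamma+t\eta\ge\tau\Gamma,\qquad\psi\le N^{-\gamma/2}\varrho,\qquad L\psi\sim N^{1/2-\xi}.
\]
From $1=\tau_1-\partial_t\tau$ we obtain, for $a\ge0$,
\begin{equation}\label{ints}
\int_v^t\frac{du}{\tau_u}\le\log\frac{\tau_v}{\tau_t}+1,\qquad\int_0^t\frac{dv}{\sqrt v\,\tau_v^{1+a}}\prec\tau_t^{-a}.
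\end{equation}

Write $G=G_t$ and $V=G-M$, and let $\cL=\sum_\alpha w_\alpha\partial_\alpha-\sum_{\alpha,\beta}\kappa(\alpha,\beta)\partial_\alpha\partial_\beta$. Then $\cL G=-G\widehat WG-2tG\SS[G]G$, so
\begin{equation}\label{flow}
\partial_tV=G\SS[V]G+\cE,\qquad\cE=\frac{\cL G}{2t},\qquad\Tr B\cE=-\frac{\cD(GBG)}{2\sqrt t}.
\end{equation}
Let $t_*$ be the supremum of the times in $[0,1]$ up to which
\begin{equation}\label{apriori}
|V_{\vu\vv}|\le N^{2\xi}\psi\quad\text{for }\vu,\vv\in\{\vx,\vy,e_1,\dots,e_N\},\qquad[G]_L\le N^{-\xi/4}.
\end{equation}
Both bounds hold with room to spare at $t=0$. We shall improve them by a power of $N$, w.o.p.\ for all $t<t_*$. Since $L_t$ is non-increasing, the event $\{t<t_*\}$ is contained in $\Omega$ for the path up to time $t$. All estimates below are on this event. They hold simultaneously in $t$ by a grid argument in $\sqrt t$.

\subsubsection*{Step 1: Error terms}
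The identity $\Im G=G(\Im Z_t)G^*=G^*(\Im Z_t)G$ gives
\begin{equation}\label{ward}
G\Gamma G^*\le\tau^{-1}\Im G,\qquad G^*\Gamma G\le\tau^{-1}\Im G .
\end{equation}
For the vectors in \eqref{apriori} we have $|V_{\vu\vv}|\le N^{-\gamma/3}\varrho$, and so $\Im G_{\vu\vu}\lap\varrho$. Therefore
\begin{equation}\label{norms}
\|G\vu\|^2+\|G^*\vu\|^2\lap\frac1\tau,\qquad\|G\|_2^2+\|V\|_2^2\lap\frac N\tau,\qquad\|G\|\lap\frac1{\tau\varrho}.
\end{equation}
Next, $\|P_IGBGP_J\|_2^2\le\|B\|^2\|P_IGG^*P_I\|_2\|P_JG^*GP_J\|_2$. The Hilbert--Schmidt norm is monotone on positive matrices, so \eqref{ward} gives $[GBG]_L\lap\|B\|[G]_L/(\tau\varrho)$. Theorem \ref{thm:err} and Lemma \ref{lem:S} now yield, for $\|B\|\le1$,
\begin{equation}\label{Eb}
\sqrt t\,|\cE_{\vu\vv}|\lap\frac{N^\xi\psi}\tau,\qquad\sqrt t\,\big(|\av{B\cE}|+\|\SS_c[\cE]\|\big)\lap\frac{N^{2\xi}}{N\tau^2\varrho}.
\end{equation}

\subsubsection*{Step 2: Stability}
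The matrix $X=\SS_c[V]$ satisfies
\[
\partial_tX=\SS[GXG]-\SS_d[GXG]+\SS_c[G\SS_d[V]G]+\SS_c[\cE].
\]
By \eqref{Sb} and \eqref{apriori}, $\SS[\Im G]\le(1+N^{-\gamma/4})\Gamma$. We use \eqref{CP} and \eqref{ward} for the first term. For the next two, \eqref{Sb} and \eqref{norms} give
\begin{equation}\label{direct}
\begin{split}
\|\SS_d[GXG]\|&\prec N^{-1}\|G\|\|G\|_2\|X\|\lap N^{-\gamma/2}\tau^{-1}\|X\|,\\
N^{-1}\|G\SS_d[V]G\|_1&\prec N^{-2}\|G\|\|G\|_2\|V\|_2\lap(N\tau^2\varrho)^{-1}.
\end{split}
\end{equation}
Consequently
\[
\|\partial_tX\|_\Gamma\le\frac{1+2N^{-\gamma/4}}\tau\|X\|_\Gamma+\frac{N^{2\xi+C\delta}}{\sqrt t\,N\tau^2\varrho^2}.
\]
By \eqref{ints}, the Gronwall factor between times $v$ and $t$ is $O(\tau_v/\tau_t)$. Since $X=0$ at $t=0$,
\begin{equation}\label{SV}
\|X\|\lap\frac{N^{2\xi}}{N\tau\varrho},\qquad\|\SS[V]\|\le\|X\|+\|\SS_d[V]\|_2\lap\psi .
\end{equation}
We integrate \eqref{flow}, using \eqref{norms}--\eqref{SV}, and obtain
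\begin{equation}\label{improved}
|V_{\vu\vv}|\lap N^\xi\psi,\qquad|\av{BV}|\lap\frac{N^{2\xi}\|B\|}{N\tau\varrho}.
\end{equation}
This improves the first bound in \eqref{apriori}. It only gives $[G]_L\lap1$, so the second bound needs two more steps.

\subsubsection*{Step 3: Operator norm of blocks}
We claim that
\begin{equation}\label{op}
\omega:=\max_{|I|,|J|\le L}\|P_IGP_J\|\lap N^{1/2+2\xi-\gamma/6},
\end{equation}
where $I,J$ are intervals. If $\tau\ge N^{-\gamma/2}$, this follows from $\|G\|\lap(\tau\varrho)^{-1}\le N^{1/2-\gamma/4}$.

Otherwise $t\ge1/2$ and $\eta/\varrho<N^{-\delta}$, so (E) holds. Let $\ell=\lfloor N^{-\gamma/6}L\rfloor$ and $Q=I\times J$ with $|I|=|J|=\ell$. Apply Lemma \ref{lem:cav} with $\ell$ in place of $L$. By \eqref{GK} and \eqref{apriori},
\[
\|G-K\|_{\max}\lap N^{-1/2}(1+\ell N^{4\xi}\psi^2)\lap N^{3\xi-\gamma/6}\psi .
\]
In particular $\|K-M\|_{\max}\le2N^{-\gamma/3}\varrho$.

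Let $\mathcal N$ be the diagonal matrix with entries $N^{-1}|\{b:(a,b)\in U\}|$. Let $\vv^{b}$ be the restriction of a vector $\vv$ to $\{a:(a,b)\in U\}$. By (E),
\[
\vv^*\SS_U[1]\vv=\sum_b(\vv^b)^*\SS[e_be_b^*]\vv^b\gtrsim\vv^*\mathcal N\vv .
\]
Lemma \ref{lem:cum} gives $|\vv^*\SS_U[Y]\vv|\le N^\epsilon\|Y\|_{\max}\,\vv^*\mathcal N\vv$ for every $Y$. Also $\Im M=M\Gamma M^*\ge N^{-C\delta}\varrho$, since $\|M^{-1}\|\lap1$. Therefore
\[
-\Im(K^{-1})\ge t\SS_U[\Im K]\ge N^{-C\delta}\varrho\,\mathcal N\ge\sigma P_{I\cup J},\qquad\sigma=N^{-C\delta}\varrho\,\ell/N .
\]
For $\vv$ supported on $I\cup J$ this gives $\sigma\|P_{I\cup J}K\vv\|^2\le\Im\vv^*K\vv\le\|\vv\|\|P_{I\cup J}K\vv\|$. Hence $\|P_IKP_J\|\le1/\sigma$, and
\[
\|P_IGP_J\|\lap\frac N{\ell\varrho}+\ell N^{3\xi-\gamma/6}\psi .
\]
The norm of an $L\times L$ block is at most $O(L/\ell)$ times the largest norm of an $\ell\times\ell$ block. Since $N/(L\varrho)\lesssim N^{1/2+\xi-\gamma/2}$, this proves \eqref{op}.

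\subsubsection*{Step 4: Hilbert--Schmidt norm of blocks}
Let $I,J$ be intervals of length at most $L_t$, and put $\Phi=\Tr P_IGP_JG^*$. By \eqref{flow} and the product rule for $\cL$, at a time $v\le t$,
\[
\partial_v\Phi=\frac{\cL\Phi}{2v}+\Tr G^*P_IG\,\SS[GP_JG^*]+2\Re\Tr P_IG\SS[V]GP_JG^* .
\]
The first term equals $-(2\sqrt v)^{-1}\big(\cD(GP_JG^*P_IG)+\cD(G^*P_IGP_JG^*)\big)$. Apart from single resolvents, a cut of the first word consists either of the word itself or of the two pieces $GP_JG^*$ and $G^*P_IG$. In both cases the product in \eqref{err} is at most $\omega^2$. The same holds for the second word. By \eqref{op}, the first term is $\lap v^{-1/2}\tau_v^{-1}N^{1+6\xi-\gamma/3}$.

By \eqref{Sb} and \eqref{norms}, the second term is $\lap L_t^2/(N\tau_v^2)$. By \eqref{SV}, \eqref{norms} and $\Phi\le N$, the third is $\lap\sqrt N\,\psi_vL_t/\tau_v$. Finally, $\Phi\lap L_t$ at time zero. Integrating, we find at time $t$
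\[
\Phi\lap L+N^{1+6\xi-\gamma/3}+L^2\psi^2+\sqrt N\,L\psi\lap N^{1-\xi}.
\]
Thus $[G]_L\le N^{-\xi/3}$ w.o.p.

Both bounds in \eqref{apriori} have been improved. By continuity, w.o.p.\ $t_*=1$ and the bounds hold at $t=1$. Since $\tau_1=\eta/\varrho$, the proposition follows from \eqref{improved}.
\end{proof}

\subsection{Proof of the local laws}
By \eqref{free}, $M$ is the Stieltjes transform of a positive matrix valued measure with total mass $1$ and normalized trace $\mu$. Its support lies in $[-N^\epsilon,N^\epsilon]$ for every $\epsilon>0$ and large $N$. In particular, $\|M\|\le\dist(z,\supp\mu)^{-1}$ and $\|\Im M\|\le\eta\dist(z,\supp\mu)^{-2}$. Below, $V=G(z)-M(z)$ and $\|B\|\le1$.

\begin{proof}[Proof of Theorem \ref{thm:out}]
Take $\gamma=1/2$ and a small $\xi$ in Proposition \ref{prop:flow}, and put $\delta'=\delta/3$.

\emph{Step 1: Away from the real axis.} Let $|z|\le N^{\delta'}$, $\dist(z,\supp\mu)\ge N^{-\delta'}$ and $\eta\ge N^{-1/4}$. Then $\eta\le\varrho\le N^\delta\eta$, and the proposition gives $V_{\vx\vy}\prec N^{3\xi-1/2}$. With $D=N^{-1/2}WG+\SS[G]G$ we have
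\[
V-M\SS[V]M=-MD+M\SS[V]V .
\]
By \eqref{CP}, the map $X\mapsto\SS[MXM]$ has norm at most $1-\eta/\varrho$ with respect to $\|\cdot\|_\Gamma$. So there is a deterministic $B'$ with $B'-\SS[MB'M]=B$ and $\|B'\|\le N^{2\delta}$, and
\[
\av{BV}=-\av{B'MD}+\av{B'M\SS[V]V}.
\]
The first term is $-N^{-1}\cD(GB'M)$. It is $\prec N^{C\xi-1}$, by Theorem \ref{thm:err} and $\|G\|_2\prec N^{1/2+3\xi}$. The second term equals $N^{-2}\sum\kappa(ab,cd)V_{bc}(VB'M)_{da}$. It obeys the same bound, since $\sum_{\alpha,\beta}|\kappa(\alpha,\beta)|\prec N^2$. Hence $\av{BV}\prec N^{C\xi-1}$.

\emph{Step 2: Absence of outliers.} Let $|E|\le N^{\delta'}/2$, $\dist(E,\supp\mu)\ge N^{-\delta'}$ and $\eta=N^{-1/4}$. The function
\[
h(x)=\prod_{j=1}^3\frac{\eta^2}{(x-E)^2+j^2\eta^2}
\]
is a linear combination, with absolute coefficients, of the functions $\eta\Im(x-E-\ii j\eta)^{-1}$. By Step 1,
\[
\Tr h(H)\prec N\eta^6N^{6\delta'}+\eta N^{C\xi}\le N^{-c}.
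\]
An eigenvalue within distance $\eta$ of $E$ would contribute at least $1/100$. So w.o.p.\ there is none. Larger eigenvalues are excluded by applying this to $2^{-j}H$ for $j\le\log_2N$, since $\|H\|\prec\sqrt N$. These matrices satisfy our assumptions with the same constants.

\emph{Step 3: The full domain.} By Step 2, w.o.p.\ $V$ is holomorphic where $\dist(z,\supp\mu)>N^{-\delta'}$, with $V(\bar z)=V(z)^*$. Let $|z|\le N^{\delta'}/2$ and $\dist(z,\supp\mu)\ge3N^{-\delta'}$. On the circle of radius $N^{-\delta'}$ around $z$ we have $\|V\|\le2N^{\delta'}$. The bounds of Step 1 hold on all but a fraction $o(1)$ of this circle. By subharmonicity of $\log|V_{\vx\vy}|$ and $\log|\av{BV}|$, they also hold at $z$. For $|z|\ge N^{\delta'}/2$, apply the maximum principle to $z^2V_{\vx\vy}$ and $z^2\av{BV}$, which are bounded at infinity. The theorem follows on taking $\xi$ to be a small multiple of $\epsilon$, with $\delta'/2$ as the exponent in the statement.
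\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:in}]
We may assume $\epsilon\le1$. Take $\gamma=\epsilon/4$, $\xi=\gamma/30$ and $\delta$ as in Proposition \ref{prop:flow}. For $|z|\ge N^\delta/2$ the claim follows from Theorem \ref{thm:out}, because $\rho(z)\gtrsim\eta/(1+|z|)^2$. For smaller $z$, (E) gives $\varrho\sim\eta+\rho(z)\lesssim N^{2\delta}\rho(z)$. If $N\eta\varrho\ge N^\gamma$, the proposition gives the claim.

Otherwise, choose $\eta_0\in(\eta,1)$ with $N\eta_0\varrho(E+\ii\eta_0)=N^\gamma$, and apply the proposition at $E+\ii\eta_0$. The function $\eta'\Im G_{\vx\vx}(E+\ii\eta')$ is increasing in $\eta'$. Hence $\Im G_{\vx\vx}(E+\ii\eta')\prec N^{2\gamma}/(N\eta')$ for $\eta'\le\eta_0$. The spectral theorem gives
\begin{equation}\label{mono}
|\partial_\eta G_{\vx\vy}|\le\eta^{-1}(\Im G_{\vx\vx}\Im G_{\vy\vy})^{1/2},\qquad|\partial_\eta\av{BG}|\le\eta^{-1}\av{\Im G}.
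\end{equation}
The same statements hold for $M$. Integration from $\eta_0$ to $\eta$ shows that $V_{\vx\vy}$ and $\av{BV}$ are $\prec N^{2\gamma}/(N\eta)$.
\end{proof}

\section{Delocalization, rigidity and universality}\label{sec:univ}
\begin{proof}[Proof of Corollary \ref{cor:rig}]
Delocalization follows from $|\vx^*\vu_j|^2\le N^{-1}\Im G_{\vx\vx}(\lambda_j+\ii/N)$. For rigidity, we use
\[
\arctan N(x-E)=\int_{1/N}^\infty\Re\frac{d\eta}{x-E-\ii\eta}.
\]
By Theorems \ref{thm:out} and \ref{thm:in}, the sum of this function over the eigenvalues differs from its integral against $N\mu$ by $O_\prec(1)$. Replacing it by $\frac\pi2\operatorname{sgn}(x-E)$ produces an error $O(1/(1+N|x-E|))$. These errors add up to $O_\prec(1)$, because $\av{\Im G(E+\ii\eta)}\prec1$ for $\eta\ge1/N$. Thus $|\{j:\lambda_j\le E\}|-N\mu((-\infty,E])\prec1$. The claim follows, since $\rho\gtrsim1$ near $E$.
\end{proof}

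For universality we follow the three-step strategy \cite{EY}. We use the following result of Landon, Sosoe and Yau \cite[Theorem 2.2 and the remark after it]{LSY}.

\begin{theorem}[\cite{LSY}]\label{thm:LSY}
Let $\sigma>0$, $N^{-1+\sigma}\le g\le N^{-\sigma}$ and $h\le N^{-\sigma}$. Let $H_0$ be deterministic and Hermitian, with $\|H_0\|\le N^C$. Suppose that $\Im\av{(H_0-z)^{-1}}\sim1$ for $|\Re z-E|\le h$ and $g\le\Im z\le10$. Add to $H_0$ a GOE or GUE matrix with off-diagonal variance $t/N$, where $gN^\sigma\le t\le N^{-\sigma}h^2$. Then the conclusion of Theorem \ref{thm:univ} holds for the sum, with $\rho(E)$ replaced by $\rho_{\mathrm{fc}}(E)$. Here $\rho_{\mathrm{fc}}$ is the density of the free convolution of the spectral measure of $H_0$ with the semicircle law of variance $t$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Let $W^{\mathrm G}$ be an independent Gaussian matrix with the covariance of $W$, and put
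\[
W_t=e^{-t}W+\sqrt{1-e^{-2t}}\,W^{\mathrm G}.
\]
By (F), $W^{\mathrm G}$ is the independent sum of a constant multiple of a GOE or GUE matrix and a Gaussian matrix $W'$ whose covariance is at least half that of $W$.

\emph{Step 1: The decay condition is preserved.} Consider $W^{\mathrm G}$ or $W'$. The conditional expectation $m_\alpha$ of an entry, given the entries in $T$, is a linear projection. If $d(\alpha,T)>0$, its covariances with those entries are the same as for $W$. Hence $\|m_\alpha\|_{L^2}\le\sqrt2\,\varkappa_T(\alpha)$, where $\varkappa_T$ refers to $W$. If $d(\alpha,T)=0$, then $\|m_\alpha\|_{L^2}\lesssim1$. The conditional expectation of a Gaussian Wick polynomial is $\wick{m_{\alpha_1}\cdots m_{\alpha_k}}$, and its norm is $\lesssim\prod_i\|m_{\alpha_i}\|_{L^2}$. So both Gaussian matrices satisfy (CD$_s$).

For independent matrices, $\wick{(w+w')_\ba}=\sum_{X\subset[k]}\wick{w_{\ba_X}}\,\wick{w'_{\ba_{X^c}}}$. Moreover $\ft(T;\ba_X)\,\ft(T;\ba_{X^c})\le\ft(T;\ba)$. Conditioning on the entries of both matrices in $T$, we see from \eqref{condexp} that (CD$_s$) is stable under independent sums. In particular, Theorem \ref{thm:in} applies to $A+N^{-1/2}W_t$, uniformly in $t$.

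\emph{Step 2: Comparison.} Let $\xi=\min\{s-1,1\}/10$ and $L=\lfloor N^{1/2-\xi}\rfloor$. Consider $\Phi=\prod_{i=1}^m\av{G(z_i)}$, where $|\Re z_i-E|\lesssim1/N$ and $|\Im z_i|=N^{-1-\epsilon}$, with $\epsilon$ small in terms of $\xi$ and $m$. Then $\partial_t\E\Phi(W_t)=-\E(\cL\Phi)(W_t)$. We claim that
\begin{equation}\label{GFT}
|\E(\cL\Phi)(W_t)|\le N^{1-\xi+C_m\epsilon}.
\end{equation}

By Theorem \ref{thm:in} and \eqref{mono}, $\|G\|_{\max}\prec N^\epsilon$ at these energies for all $\eta\ge N^{-1-\epsilon}$. So $\Omega$ holds w.o.p.\ with $\nu=\xi/2$, for the path that first switches on $W_t$ at $\eta=N$ and then lowers $\eta$. Using also $|(G^2)_{ab}|\le\|G\|_{\max}/\eta$, we get
\[
\partial_{\alpha_1}\cdots\partial_{\alpha_k}\Phi\prec N^{m\epsilon}(\theta/L)^k,\qquad\theta=LN^{\epsilon-1/2}\le N^{\epsilon-\xi}.
\]
By inserting matrices $\Delta^\beta$, we can write $\partial_\alpha\Phi=\Tr\Delta^\alpha Y$, with $Y$ a sum of polynomially many words. So \eqref{onebox} holds for $f_\alpha=\mathbf 1(\alpha\in Q)\partial_\alpha\Phi$.

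By \eqref{matching} and \eqref{cumHS}, $\sum_{\text{cells}}|S|^{1/2}\prec L$ and $\sum_{\ba\in U^k}|\kappa(\ba)|\prec L^k$. Therefore all terms of \eqref{onebox} with $n\ge2$ are $\prec N^{m\epsilon}\theta^3$. For $n=0,1$, \eqref{cn} gives $c_n(\alpha,\bb)\prec N^{m\epsilon}(\theta/L)^{n+1}$. We set to zero every coefficient that exceeds $N^{m\epsilon}L^{-n-1}$ in modulus. This preserves $\cF_{U^c}$-measurability, and w.o.p.\ it changes nothing.

Now we take expectations. For $\alpha\in Q$ we have $\ft(U^c;\alpha,\bb)\lesssim1/L$, and so $\ft^s\lesssim L^{1-s}\ft$. By \eqref{MS} and Cauchy--Schwarz,
\[
\sum_{Q\times U^n}\varkappa_{U^c}(\alpha,\bb)\prec L^{1-s}L^{n+1}.
\]
By \eqref{condexp}, the terms with $n=0,1$ have expectation $\prec N^{m\epsilon}L^{1-s}$.

For the terms with $\beta\notin U$, test (CD$_s$) with linear functions and use $b_1\prec1$. This gives $\sum_{\beta:\,d(\alpha,\beta)\ge r}|\kappa(\alpha,\beta)|^2\prec r^{-2s}$, and hence $\sum_{\beta\notin U}|\kappa(\alpha,\beta)|\prec L^{1-s}$. Altogether
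\[
|\E\cL\Phi|\prec N^{m\epsilon}(N/L)^2(\theta^3+L^{1-s}).
\]
Since $L^{1-s}\lesssim N^{-4\xi}$, this proves \eqref{GFT}.

Fix $t=N^{-1+\xi/2}$. Then $\E\Phi(W_t)-\E\Phi(W)=O(N^{-\xi/4})$. For $\phi\in C_c^\infty(\mathbb R)$, convolution with the Poisson kernel of width $N^{-\epsilon}$ changes $\phi(x)$ by $O(N^{-\epsilon/2}/(1+x^2))$. Thus
\[
\Tr\phi(N(H-E))=\frac1\pi\int\phi(x)\Im\av{G(E+x/N+\ii N^{-1-\epsilon})}\,dx+O_\prec(N^{-\epsilon/2}).
\]
So the mixed moments of such linear statistics agree for $W$ and $W_t$ up to $O(N^{-c})$. The same follows for the correlation functions, by expanding the test function in a Fourier series and using inclusion--exclusion.

\emph{Step 3: Gaussian divisible matrices.} The matrix $A+N^{-1/2}W_t$ is the sum of a matrix $H_0$ and an independent GOE or GUE matrix with variance $t'/N$, where $t'\sim t$. By Step 1, $H_0$ satisfies the hypotheses of Theorem \ref{thm:in}. By \eqref{free}, its self-consistent density $\rho_0$ obeys $|\rho_0(z)-\rho(z)|\lesssim\sqrt t/\eta^2$. With \eqref{holder}, this gives $\rho_0=\rho+O(N^{-c})$ uniformly.

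Put $m_0(z)=\av{(H_0-z)^{-1}}$, $g=N^{-1+\xi/4}$ and $h=N^{-1/10}$. Then w.o.p.\ $\Im m_0(z)=\pi\rho(z)+O(N^{-c})\sim1$ in the region required by Theorem \ref{thm:LSY}. We apply that theorem conditionally on $H_0$.

It remains to compare the densities. By subordination \cite{Bia}, $\pi\rho_{\mathrm{fc}}(E)=\Im m_0(\zeta)$ for a point $\zeta$ with $|\zeta-E|\le\sqrt{t'}$ and $t'\av{|H_0-\zeta|^{-2}}\le1$. Since $\av{|H_0-\zeta|^{-2}}$ decreases with $\Im\zeta$ and $t'\gg g$, we must have $\Im\zeta\ge g$. Hence $\rho_{\mathrm{fc}}(E)=\rho(E)+O(N^{-c})$, which completes the proof.
\end{proof}

\section{Proof of optimality}\label{sec:opt}
In this section we identify $\alpha$ with $\alpha^t$, and use the entries on and above the diagonal as coordinates. Let $\P_0$ be the GOE law, under which they are independent centred Gaussians of variance $1+\delta_{ab}$.

\subsection{Proof of Theorem \ref{thm:opt}(a)}
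Let $W=\sqrt{1+\sigma N^{-s}}\,W_0$, where $W_0$ has law $\P_0$ and $\sigma$ is an independent uniform sign. The covariance is that of the GOE, so (A), (B), (E) and (F) hold.

Write $q_T(u)=\frac12\sum_{\alpha\in T}u_\alpha^2\,\E w_\alpha^2$ and $q=q_T+q_{T^c}$. Then
\[
\E\Big[\frac{e^{u\cdot w}}{\E e^{u\cdot w}}\,\Big|\,\cF_T,\sigma\Big]=\exp\Big(\sum_{\alpha\in T}u_\alpha w_\alpha-q_T\Big)\,\frac{\exp(\sigma N^{-s}q_{T^c})}{\cosh(N^{-s}q)} .
\]
A variable $u_\alpha$ with $\alpha\notin T$ enters only through $N^{-s}u_\alpha^2$. If $\ba$ contains $m$ distinct labels outside $T$, it follows from \eqref{condexp} that $\varkappa_T(\ba)\le C_kN^{-sm}$. On the other hand, $\ft(T;\ba)\ge(2N)^{-m}$. Thus (CD$_s$) holds.

By the local law for the GOE,
\[
\av{G(\ii)}=\frac{2\ii}{1+\sqrt{5+4\sigma N^{-s}}}+O_\prec(N^{-1}).
\]
The two values of the main term differ by a quantity of order $N^{-s}$. At least one of them is at distance $\gtrsim N^{-s}$ from $\av{M(\ii)}$. \qed

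\subsection{Proof of Theorem \ref{thm:opt}(b)}
We tilt $\P_0$ by a local statistic whose low degree Hermite components have been suppressed. The tilt becomes invisible once a square of side slightly larger than $\sqrt N$ is hidden.

\subsubsection*{Step 1: Construction}
Fix a nonzero $\phi\in C_c^\infty(\mathbb R)$ with $\phi\ge0$. For $H=N^{-1/2}W$, put $\Psi=\exp(-\Tr\phi(NH))\in[0,1]$. The local law and \eqref{mono} give $\partial_\ba\av{G(\zeta/N)}\prec N^{-k/2}|\Im\zeta|^{-k-2}$ for bounded $\zeta$ and $\ba$ of length $k$. The Helffer--Sj\"ostrand formula, with an almost analytic extension of high order, then yields
\begin{equation}\label{dPsi}
\|\partial_\ba\Psi\|_{L^4(\P_0)}\prec N^{-k/2}.
\end{equation}

Fix a large integer $R$. Let $\sigma=R^{-1/2}$ and
\[
t_j=N^{-1+\sigma(1+j/R)},\qquad c_j=\prod_{i\ne j}\frac{t_i}{t_i-t_j},\qquad1\le j\le R .
\]
The $c_j$ are the Lagrange weights for extrapolation to zero. They satisfy $\sum c_j=1$ and $\sum|c_j|\to1$. Let $\mathsf P_t$ be the Ornstein--Uhlenbeck semigroup of $\P_0$, and define
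\[
\Theta=\Psi-\sum_jc_j\mathsf P_{t_j}\Psi,\qquad d\P=(1+\Theta/4)\,d\P_0 .
\]
We have $\E_0\Theta=0$, and $|\Theta|\le2$ for large $N$. So $\P$ is a probability measure with density between $1/2$ and $3/2$. The function $\Theta$ also satisfies \eqref{dPsi}.

\subsubsection*{Step 2: Hiding a square}
Let $Q=I\times J\subset[N]^2$ with $|I|=|J|\ge N^{1/2+4\sigma}$. We claim that
\begin{equation}\label{hide}
\big\|\E_0[\Theta\mid w_\alpha,\ \alpha\notin Q]\big\|_{L^2(\P_0)}\lesssim N^{-\sqrt R}.
\end{equation}
The orthonormal Hermite basis is indexed by multigraphs $\mathfrak g$ on $[N]$, with loops allowed. The weights $\widehat\Psi(\mathfrak g)^2$ have total mass at most one and are invariant under permutations of $[N]$. The conditional expectation retains the graphs with no edge in $Q$.

If $\mathfrak g$ has $n$ edges, then $\widehat\Theta(\mathfrak g)=(1-\sum_jc_je^{-nt_j})\widehat\Psi(\mathfrak g)$. The multiplier is bounded. By the interpolation remainder formula it is also at most $(nt_R)^R$ in modulus. So the graphs with $n\le N^{1-3\sigma}$ contribute at most $N^{-\sqrt R}$ to \eqref{hide}.

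Let $X$ be a row or the diagonal. The $k$-th factorial moment of the number of edges in $X$, with respect to the weights, is $\lesssim\sum_{\ba\in X^k}\|\partial_\ba\Psi\|_{L^2}^2\prec1$. Hence, up to a weight $O(N^{-D})$ for every $D$, each vertex lies in at most $N^\sigma$ edges and there are at most $N^\sigma$ loops. Such a graph with $n>N^{1-3\sigma}$ contains a matching of $\lfloor N^{1-4\sigma}/4\rfloor$ edges.

Shrink $I$ and $J$ by half to make them disjoint. Apply a uniform random permutation to the graph, and reveal the images of the matching edges one at a time. The matching covers $o(N)$ vertices, so w.o.p.\ half of $I$ and half of $J$ remain unused. As long as they do, each edge lands in $Q$ with conditional probability $\gtrsim N^{-1+8\sigma}$. So w.o.p.\ some edge lands in $Q$. By permutation invariance, this proves \eqref{hide}.

\subsubsection*{Step 3: The decay condition}
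Let $\He_\bb$ denote the Wick polynomials of $\P_0$. Comparing generating functions shows that the cumulant $\kappa(f,w_{\alpha_1},\dots,w_{\alpha_k})$ under $\P$ is a sum of $O_k(1)$ terms
\[
\pm\,\E[f\He_{\bb_0}]\prod_{j\ge1}\E\He_{\bb_j},
\]
where $\ba$ is partitioned into the tuples $\bb_j$. Let $f$ be $\cF_T$-measurable with $\|f\|_{L^2}\le1$; this includes $f=1$. Every factor is $O(1)$. If $\bb$ has $n\ge1$ labels outside $T$, counted with multiplicity, then
\begin{equation}\label{ibp}
\E[f\He_\bb]=\tfrac14\E_0[f\He_\bb\Theta]\prec N^{-n/2},
\end{equation}
by Gaussian integration by parts and \eqref{dPsi}.

Suppose first that $d(\alpha_i,T)\le N^{1/2+5\sigma}$ for all $i$. Then \eqref{ibp}, compared with the star-shaped tree, gives $\varkappa_T(\ba)\prec N^{5\sigma k}\ft(T;\ba)$.

Otherwise some $\alpha_i$ is farther from $T$. Then there is a square as in Step 2 that avoids $T$ and all of $\ba$. In the factor containing $\alpha_i$, we may replace $\Theta$ by the conditional expectation in \eqref{hide}. Its $L^4$ norm is $O(N^{-\sqrt R/2})$, while $\ft(T;\ba)\ge(2N)^{-k}$.

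In both cases, for $N\ge N_0(R)$,
\[
\varkappa_T(\ba)\le N^{6\sigma k}\,\ft(T;\ba)\qquad\text{for all }k\le\sqrt R/4 .
\]
If $R=R(N)$ tends to infinity sufficiently slowly, this gives (CD$_1$).

By \eqref{hide}, the means and covariances under $\P$ then differ from those of the GOE by $O(N^{-D})$, for every $D$. Centring does not affect $\varkappa_T$. Hence (A), (B), (E) and (F) hold, and $\rho(0)\to1/\pi$ by \eqref{free} and \eqref{holder}.

\subsubsection*{Step 4: Failure of universality}
Under $\P_0$, $\Tr\phi(NH)$ converges in law to a linear statistic $\Lambda$ of the GOE bulk process. This variable is not constant, and it is determined by its moments. Fix $R$ and apply Theorem \ref{thm:LSY} to $H_0=e^{-t_j}H$, as in Step 3 of the proof of Theorem \ref{thm:univ}. This shows that $\mathsf P_{t_j}\Psi\to\E e^{-\Lambda}$ in probability. Therefore
\[
\E\Psi-\E_0\Psi=\tfrac14\E_0[\Psi\Theta]\longrightarrow\tfrac14\operatorname{Var}(e^{-\Lambda})>0 .
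\]
This remains true when $R(N)$ grows sufficiently slowly. If all local correlation functions under $\P$ converged to those of the GOE, then the moments of $\Tr\phi(NH)$ would converge to those of $\Lambda$. We would then have $\E\Psi-\E_0\Psi\to0$, a contradiction. \qed

\begin{thebibliography}{99}
\bibitem{AC} A.~Adhikari and Z.~Che, \emph{Edge universality of correlated Gaussians}, Electron. J. Probab. 24 (2019).
\bibitem{AEK16} O.~Ajanki, L.~Erd\H os and T.~Kr\"uger, \emph{Local spectral statistics of Gaussian matrices with correlated entries}, J. Stat. Phys. 163 (2016).
\bibitem{AEK} O.~Ajanki, L.~Erd\H os and T.~Kr\"uger, \emph{Stability of the matrix Dyson equation and random matrices with correlations}, Probab. Theory Related Fields 173 (2019), arXiv:1604.08188.
\bibitem{AEKS} J.~Alt, L.~Erd\H os, T.~Kr\"uger and D.~Schr\"oder, \emph{Correlated random matrices: band rigidity and edge universality}, Ann. Probab. 48 (2020), arXiv:1804.07744.
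\bibitem{BDM} M.~Banna, I.-M.~Dabo and F.~Merlev\`ede, \emph{Spectral universality for matrices with non-linear correlated entries}, arXiv:2609.39793.
\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm, \emph{Noise sensitivity of Boolean functions and applications to percolation}, Publ. Math. IH\'ES 90 (1999).
\bibitem{Bia} P.~Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. 46 (1997).
\bibitem{Che} Z.~Che, \emph{Universality of random matrices with correlated entries}, Electron. J. Probab. 22 (2017).
\bibitem{EHR} L.~Erd\H os, J.~Henheik and V.~Riabov, \emph{Cusp universality for correlated random matrices}, arXiv:2410.06813.
\bibitem{EKS} L.~Erd\H os, T.~Kr\"uger and D.~Schr\"oder, \emph{Random matrices with slow correlation decay}, Forum Math. Sigma 7 (2019), arXiv:1705.10661.
\bibitem{EL} L.~Erd\H os and J.~Lee, \emph{Mesoscopic eigenvalue statistics for correlated random matrices}, arXiv:2607.05848.
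\bibitem{EY} L.~Erd\H os and H.-T.~Yau, \emph{A Dynamical Approach to Random Matrix Theory}, Amer. Math. Soc., 2017.
\bibitem{FMPW} Z.~Fan, R.~Ma, E.~Paquette and Z.~Wang, \emph{Anisotropic local law for non-separable sample covariance matrices}, arXiv:2602.17960.
\bibitem{FKK} M.~Fleermann, W.~Kirsch and T.~Kriecherbauer, \emph{Local semicircle law for Curie--Weiss type ensembles}, arXiv:1907.08782.
\bibitem{GS} L.~Giraitis and D.~Surgailis, \emph{Multivariate Appell polynomials and the central limit theorem}, in: Dependence in Probability and Statistics, Birkh\"auser, 1986.
\bibitem{HT} U.~Haagerup and S.~Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. 162 (2005).
\bibitem{HRS} J.~W.~Helton, R.~Rashidi Far and R.~Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math. Res. Not. (2007).
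\bibitem{HL} J.~Huang and B.~Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields 175 (2019).
\bibitem{LSY} B.~Landon, P.~Sosoe and H.-T.~Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. 346 (2019), arXiv:1609.09011.
\bibitem{Leh} F.~Lehner, \emph{Computing norms of free operators with matrix coefficients}, Amer. J. Math. 121 (1999).
\bibitem{MM} R.~Ma and T.~Misiakiewicz, \emph{The anisotropic local law for sample covariance matrices under quadratic-form concentration}, arXiv:2609.09440.
\bibitem{MS} J.~A.~Mingo and R.~Speicher, \emph{Sharp bounds for sums associated to graphs of matrices}, J. Funct. Anal. 262 (2012).
\bibitem{SW} P.~von Soosten and S.~Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019), arXiv:1906.10677.
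\end{thebibliography}
\end{document}
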